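\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\newtheorem*{thmone}{Theorem 1.1}
\newtheorem*{thmtwo}{Theorem 1.2}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\FR}{\operatorname{FillRad}}

\title[Closed Geodesics on Collapsed Three-Manifolds]{Lengths of Closed Geodesics on Collapsed Three-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a closed Riemannian $3$-manifold with sectional curvature at least $-1$. We show that if the volume of $M$ is below a universal threshold, then $M$ has a closed geodesic of length at most
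$$C\vol(M)^{1/3},$$
where $C$ is universal. No diameter bound or upper curvature bound is assumed. This answers Gromov's question on the shortest closed geodesic for $3$-manifolds that are collapsed with a lower curvature bound. For orientable $M$ we prove the stronger statement that the length is at most a constant times the filling radius.
\end{abstract}

\maketitle

\section{Introduction}

For a closed connected Riemannian $n$-manifold $M$, let $l(M)$ be the length of a shortest non-constant closed geodesic. M. Gromov \cite{gromov} asked whether $l(M)\le c(n)\vol(M)^{1/n}$. We study this question in dimension three, for manifolds that are {\em collapsed}, meaning that the volume is small on the scale of a lower bound for the sectional curvature.

Our estimate involves the {\em filling radius} $\FR(M)$. This is the infimum of those $r$ for which $M$, embedded in $L^\infty(M)$ by its distance functions, is null-homologous in its $r$-neighborhood. It is at most $c(n)\vol(M)^{1/n}$ by \cite{gromov}, and it can be much smaller.

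\begin{thm}\label{main}
There are constants $c,C>0$ such that every closed oriented Riemannian $3$-manifold $M$ with $\sec\ge -c/\FR(M)^2$ satisfies $l(M)\le C\,\FR(M)$.
\end{thm}

In Section \ref{sec:app} we deduce the following form of Gromov's inequality.

\begin{thm}\label{volume}
There are constants $v_0,C>0$ with the following property. If $M$ is a closed Riemannian $3$-manifold with $\sec\ge-1$ in which every unit ball has volume at most $v\le v_0$, then $l(M)\le Cv^{1/3}$. In particular, $l(M)\le C\vol(M)^{1/3}$ whenever $\vol(M)\le v_0$.
\end{thm}

Small round spheres show that the exponent is optimal. The constants come from a compactness argument and are not explicit. The curvature hypothesis is used throughout the proof, and we do not answer Gromov's question for arbitrary metrics on $S^3$.

\subsection{Background and Motivation}

Gromov \cite{gromov} proved his inequality for essential manifolds, where the geodesic can be found by minimizing length in a homotopy class. Among closed orientable $3$-manifolds, this leaves $S^3$ and the connected sums of copies of $S^2\times S^1$. For the $2$-sphere the inequality is due to C. Croke \cite{croke}, and S. Sabourau \cite{sabourau} proved the version with the filling radius. A. Treibergs \cite{treibergs} and Croke \cite{croke} treated convex hypersurfaces. On $S^3$, Croke \cite{croke3} bounded, in terms of volume, the smaller of $l(M)$ and the least distance between antipodal points. See the survey of Croke and M. Katz \cite{crokekatz}, and the introduction of I. Beach \cite{beach} for a recent account.

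Several bounds are known under curvature assumptions. A. Nabutovsky and R. Rotman \cite{nr03} bounded $l(M)$ in terms of a lower bound on sectional curvature, an upper bound on diameter and a {\em lower} bound on volume. N. Wu and Z. Zhu \cite{wuzhu} obtained a result of the same kind for $4$-manifolds with bounded Ricci curvature. These estimates give no information when the volume tends to zero. Rotman \cite{rotman} bounded $l(M)$ under a positive lower bound on Ricci curvature. Y. Liokumovich, D. Maximo and Rotman \cite{lmr} did so in dimension three under a positive lower bound on scalar curvature. These two bounds do not improve as the volume decreases.

If the sectional curvature is bounded on both sides, small volume forces a short closed geodesic by Klingenberg's lemma. With a lower bound alone this reasoning fails, since a collapsed circle can slide a long way and then shrink to a point. Min-max arguments also meet a difficulty: O. Alshawa and H. Y. Cheng \cite{alshawacheng} showed that, in general, the volume and diameter of a $3$-sphere do not control its sweepouts by loops.

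\subsection{Outline of Proof of Theorem \ref{main}}

We consider a sequence of counterexamples and describe it locally by the collapsing theory of T. Shioya and T. Yamaguchi \cite{sy00,sy05}. That description is topological, so we first show that homotopies inside a collapsed ball can be replaced by homotopies through short loops. Here we use the shortening technique of Nabutovsky and Rotman \cite{nr13}, in the form given by I. Beach, H. Contreras-Peruyero, E. Griffin, Rotman and C. Searle \cite{bcgrs}.

If all short loops contract through short loops, a filling of $M$ yields a sweepout by short loops. Otherwise we choose a short loop $z_x$ at each point $x$, consistently up to inversion. Where $M$ looks like a surface, $z_x$ is the collapsed circle. Its class must be continued along tubes with torus cross-section, where it could become long. We show that if it did, some other loop would be trapped and would converge to a short closed geodesic.

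The loops $z_x$ form a continuous family over the region where they are essential. This family has a boundary, but the formal combination $(1-z_x)^3$ is a cycle in the free loop space. We show that it is not homologous to a cycle of point curves.

\subsection{Organization}

Section \ref{sec:cycles} gives two curvature-free criteria for the existence of a short closed geodesic. Section \ref{sec:local} contains the local shortening results. In Section \ref{sec:main} we construct the loops $z_x$ and prove Theorem \ref{main}. Section \ref{sec:app} contains the applications.

\section{Existence of Non-Trivial Cycles of Short Loops}\label{sec:cycles}

Paths are Moore paths with the uniform topology, so the trivial loop is a strict unit for concatenation. We suppress reparametrizations. We write $\bar\alpha$ for the reverse of $\alpha$, $[x,y]$ for a minimizing geodesic, and $\Omega_xM$ for the space of loops at $x$. Two paths are {\em $c$-homotopic} if they are homotopic, with fixed endpoints, through paths of length at most $c$. A loop is {\em $c$-contractible} if it is $c$-homotopic to the trivial loop.

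Let $\Lambda^LM$ be the space of free loops of length at most $L$. If $l(M)>L$, Birkhoff's process deforms every compact family in $\Lambda^LM$ to point curves without increasing lengths. In particular, every cycle in $\Lambda^LM$ is then homologous to a cycle of point curves.

The first criterion combines Gromov's extension argument \cite{gromov} with the low-dimensional cells of the cobar construction of J. F. Adams \cite{adams}.

\begin{prop}\label{sweep}
Let $M$ be a closed oriented Riemannian $3$-manifold and $c\ge7\FR(M)$. If every loop of length at most $7\FR(M)$ is $c$-contractible, then $l(M)\le12c$.
\end{prop}

\begin{proof}
Fill a fundamental cycle of $M$ by a singular $4$-chain in $L^\infty(M)$ that nearly realizes the filling radius, and subdivide it finely. Let $P$ be the complex formed by its simplices and their faces. Let $Q\subset P$ be the subcomplex carrying the fundamental cycle, and put $K=P^{(2)}\cup Q$. Sweep out each triangle $ijk$ by a family $h_{ijk}$ of paths from $i$ to $k$, running from the edge $e_{ik}$ to $e_{ij}e_{jk}$.

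Define $g:K\to M$ as follows. Vertices go to nearest points, edges go to minimizing geodesics, and the simplices of $Q$ are straightened geodesically. Thus $g_*[Q]=[M]$. The boundary of each remaining triangle is mapped to a loop of length at most $7\FR(M)$. By hypothesis, we can extend $g$ so that all paths $g\circ h_{ijk}$ have length at most $2c$.

Regard $h_{ijk}$ as a $1$-chain of paths. For a tetrahedron $\tau=0123$, the chain
$$A_{0123}=h_{013}+e_{01}h_{123}-h_{012}e_{23}-h_{023}$$
is a cycle. Hence $a(\tau)=A_{0123}\bar e_{03}$ is a $1$-cycle of loops, and it sweeps each face of $\tau$ once. In a $4$-simplex $\Delta=01234$, expansion gives
$$e_{01}A_{1234}-A_{0234}+A_{0134}-A_{0124}+A_{0123}e_{34}=\partial(h_{012}\times h_{234}).$$
Append $\bar e_{04}$ to every term. The first term becomes homologous to $a(1234)$, by moving the base point along $e_{01}$ and then applying $h_{014}$. The last term on the left becomes homologous to $a(0123)$, by applying $h_{034}$. We obtain a $2$-chain $E(\Delta)$ of loops in the $2$-skeleton of $\Delta$ with $\partial E(\Delta)=a(\partial\Delta)$. Each of its loops consists of at most six pieces, each contained in an edge or in a path of some $h_{ijk}$.

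For a tetrahedron $\tau$ of $Q$, fill $a(\tau)$ by a $2$-chain $b(\tau)$ of loops in $\tau$, by coning. Extend $E$ and $b$ linearly. Then $Z=E([P])-b([Q])$ is a $2$-cycle of loops in $K$, and $g_*Z$ lies in $\Lambda^{12c}M$.

Consider the $3$-cycle in $K$ swept out by $Z$. The part coming from $E$ lies in $K^{(2)}$. The chain $b(\tau)$ sweeps out $\pm\tau$ modulo $\partial\tau$, with a sign independent of $\tau$. Since $H_3(K)\to H_3(K,K^{(2)})$ is injective, $Z$ sweeps out $\pm[Q]$. So $g_*Z$ sweeps out $\pm[M]$, whereas a cycle of point curves sweeps out zero.
\end{proof}

A {\em section} over a map $\pi:N\to M$ is a continuous family of loops $s(y)$, $y\in N$, with $s(y)$ based at $\pi(y)$. A triangulation of $M$ will be called {\em fine} if its mesh is negligible compared with the convexity radius and the lengths under discussion. Within the star of a vertex we move base points along short geodesics without comment. The next proof uses the classical principle that a covering by $k$ contractible sets makes $k$-fold products vanish.

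\begin{prop}\label{section}
Let $M$ be a closed oriented Riemannian $3$-manifold with a fine triangulation. Let $N_0$ be a union of tetrahedra, $\pi:N\to N_0$ a double cover, and $s$ a section over $\pi$ by loops of length at most $\sigma$. Suppose that
\begin{enumerate}
\item $s(y)$ is $\sigma$-contractible for each vertex $y$ over $\partial N_0$; and
\item for some vertex $p\in N_0$, the two loops over $p$ represent $z$ and $z^{-1}$, where $z$ has infinite order in $\Gamma=\pi_1(B(p,20\sigma),p)$.
\end{enumerate}
Then $l(M)\le9\sigma$.
\end{prop}

\begin{proof}
Put $\partial N=\pi^{-1}(\partial N_0)$. For $j=0,1,2$, let $A_j$ be the union of the closed stars, in the second barycentric subdivision of $\partial N$, of the barycenters of its $j$-simplices. These three sets cover $\partial N$, and each is a disjoint union of small contractible complexes. By (1), $s|_{A_j}$ is homotopic to the trivial section through sections of length at most $2\sigma$. Extending this homotopy over $N$, we deform $s$, through sections of length at most $3\sigma$, to a section $s_j$ that is trivial on $A_j$.

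For $J\subset\{0,1,2\}$, let $s_J$ be the pointwise concatenation of the $s_j$, $j\in J$, in increasing order. Orient $N$ by $\pi$ and set
$$Z=\sum_J(-1)^{|J|}(s_J)_\#[N].$$
On $A_j$ we have $s_J=s_{J\cup\{j\}}$, so the boundary terms cancel in pairs. Thus $Z$ is a $3$-cycle in $\Lambda=\Lambda^{9\sigma}M$.

Choose $q$ interior to a tetrahedron of $N_0$ with vertex $p$, and a small convex ball $D$ about $q$. The loops in $\Lambda$ based in $D$ split into disjoint open sets $U_g$ according to their class $g\in\Gamma$. Excision and evaluation at the base point give a homomorphism
$$H_3(\Lambda)\to\bigoplus_gH_3(U_g,U_g\setminus\Omega_qM)\to\bigoplus_gH_3(D,D\setminus q)=\Z[\Gamma].$$
It sends cycles of point curves to multiples of $1$. It sends $Z$ to $(1-z)^3+(1-z^{-1})^3$, which is not a multiple of $1$.
\end{proof}

\section{Shortening Loops in Collapsed Balls}\label{sec:local}

Parts (1) and (2) of the following lemma are local forms of the construction in \cite{nr13} and \cite[Lemmas 3.4 and 3.8]{bcgrs}. We write $d_x$ for the distance from $x$, and assume that the closed balls involved are compact.

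\begin{lem}\label{shorten}
Suppose that every loop at $x$ of length at most $3r$ is $c$-contractible, where $c\ge3r$.
\begin{enumerate}
\item For each path $\gamma:[0,1]\to\bar B(x,r)$ starting at $x$, there is a continuous family of paths $\beta^t$ from $x$ to $\gamma(t)$ of length at most $2c$. The path $\beta^0$ is trivial, and so is $\beta^1$ if $\gamma(1)=x$.
\item Let $F_u$, $u\in D^m$, be a family of paths in $\bar B(x,r)$ from $x$ to $y$, of length at most $c$ for $u\in\partial D^m$. Then $F|_{\partial D^m}$ extends over $D^m$ by paths from $x$ to $y$ of length at most $5(m+1)c$.
\item If $|\nabla d_x|>b>0$ on $\{r\le d_x\le R\}$, then every loop at $x$ in $B(x,R)$ of length $L$ is $(L+2c+R/b)$-contractible.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Divide $\gamma$ into arcs of very small diameter, with endpoints $y_k$. The loop $[x,y_k][y_k,y_{k+1}][y_{k+1},x]$ is $c$-contractible. Hence $[x,y_k][y_k,y_{k+1}]$ is $(c+r)$-homotopic to $[x,y_{k+1}]$. Run this homotopy while $\gamma(t)$ traverses the $k$-th arc, and join the endpoint to $\gamma(t)$ by a short geodesic.

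(2) Triangulate $D^m$ so finely that, for $u,v$ in one simplex, $F_u(t)$ and $F_v(t)$ are joined by a unique very short geodesic $j^t_{uv}$. We construct a continuous family of paths $H^t_u$ from $x$ to $F_u(t)$, trivial for $t=0$. On $\partial D^m$ take $H^t_u=F_u|_{[0,t]}$, and at the other vertices use (1).

Suppose $H$ is defined on the boundary of a simplex with center $w$, and let $\beta^t$ be given by (1) for $F_w$. For $v$ on the boundary, consider
$$H_v^{st}\,j^{st}_{vw}\,\bar\beta^{st}\,\beta^t,\qquad 0\le s\le1.$$
At $s=0$ this is $\beta^t$, which does not depend on $v$. At $s=1$, cancelling the backtrack leaves $H^t_vj^t_{vw}$. Perform these two homotopies as $u$ moves radially from $w$ to $v$, append $j^t_{wu}$, and cancel the remaining backtrack near $v$. This extends $H$ over the simplex and adds at most $5c$ to the length bound. The paths $H^1_u$ give the required extension.

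(3) A gradient-like flow gives a retraction $\varrho$ of $B(x,R)$ onto $\bar B(x,r)$ along tracks of length at most $R/b$. Given the loop $\alpha$, apply (1) to $\varrho\circ\alpha$. At time $t$ follow $\beta^t$, then the reversed track of $\alpha(t)$, and then $\alpha|_{[t,1]}$. These loops contract $\alpha$.
\end{proof}

\begin{definition}
A sequence of pointed orientable Riemannian $3$-manifolds $(N_i,x_i)$ is {\em admissible} if $\sec\ge-\kappa_i$ with $\kappa_i\to0$, the balls $\bar B(x_i,R_i)$ are compact for some $R_i\to\infty$, and the sequence converges to a non-compact space $(X,x)$.
\end{definition}

The limit $X$ is an Alexandrov space of non-negative curvature; see \cite{bgp} for the basic theory. We pass to subsequences freely, and statements about $N_i$ are meant for large $i$. We need two known results. Their proofs are local, so they apply to admissible sequences.

\begin{thm}[{Shioya--Yamaguchi \cite{sy00}, \cite[Section 3]{sy05}}]\label{SY}
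Suppose $\dim X\le2$. Each bounded subset of $X$ lies in a compact connected subsurface or interval $Y$ for which there are domains $D_i\subset N_i$ and projections $D_i\to Y$, realizing the convergence, with the following properties.
\begin{enumerate}
\item If $\dim X=2$, the projection is the orbit map of a local circle action whose orbits have lengths tending to zero. The fixed points are the points over $\partial X$. Exceptional orbits occur only over interior points of cone angle at most $\pi$.
\item If $\dim X=1$, the projection is a bundle with fiber $S^2$ or $T^2$ away from the endpoint of $X$. The preimage of an interval containing the endpoint is a $3$-ball, a solid torus, or a twisted $I$-bundle over $\R P^2$ or the Klein bottle.
\end{enumerate}
\end{thm}

The second result is Yamaguchi's rescaling theorem \cite[Theorem 3.2]{yamaguchi}, with the uniform gradient bound given by T. Fujioka \cite{fujioka}.

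\begin{thm}\label{rescale}
For all sufficiently small $r,b>0$ there are points $\hat x_i\to x$ such that, along a subsequence, one of the following holds.
\begin{enumerate}
\item $|\nabla d_{\hat x_i}|>b$ on $\bar B(\hat x_i,r)\setminus\{\hat x_i\}$.
\item There are $\delta_i\to0$ such that $|\nabla d_{\hat x_i}|>b$ on $\{2\delta_i\le d_{\hat x_i}\le r\}$, and $(\delta_i^{-1}N_i,\hat x_i)$ converges to a space of dimension greater than $\dim X$.
\end{enumerate}
\end{thm}

We call $W_i=B(\hat x_i,r)$ the {\em local model} at $x_i$. Decreasing $r$ does not change its homotopy type. In case (1), which always holds if $\dim X=3$, it is contractible. By nesting such balls with the domains of Theorem \ref{SY}, we find the homotopy type in the other cases:
$$
\begin{array}{c|c|c}
 & x\notin\partial X & x\in\partial X\\ \hline
\dim X=2 & S^1 & \text{a point}\\
\dim X=1 & S^2\text{ or }T^2 & \text{a point},\ S^1,\ \R P^2\text{ or the Klein bottle}
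\end{array}
$$
We call the last two types {\em twisted}. A sequence of paths, or of families of paths, is {\em small} if the maximal length tends to zero. The goal of this section is the following.

\begin{prop}\label{local}
Let $(N_i,x_i)$ be admissible, with local models that are not twisted. Let $f_i:S^j\to\Omega_{x_i}N_i$, where $j\in\{0,1,2\}$, be a small sequence of maps that are null-homotopic in $\Omega_{x_i}W_i$. Then, along a subsequence, the $f_i$ have small null-homotopies.
\end{prop}

Call $(N_i,x_i)$ {\em tame} if every small sequence of loops at $x_i$ has small contractions. Equivalently, for each $c>0$ there is $r>0$ such that, for large $i$, the loops at $x_i$ of length at most $3r$ are $c$-contractible.

Tameness implies the conclusion of Proposition \ref{local}. Indeed, a null-homotopy in $W_i$ can be moved into $B(x_i,r)$ for any fixed $r$, and then shortened by Lemma \ref{shorten}(2). The same applies to families of paths from $x_i$ to a nearby point.

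\begin{lem}\label{net}
Let $(N_i,x_i)$ be admissible. Assume that $B(x_i,2)\subset B(x_i,R)$ is a homotopy equivalence for each fixed $R\ge2$. Assume also that, for some $\rho,c>0$, all loops of length at most $\rho$ based in $B(x_i,10)$ are $c$-contractible. Then, along a subsequence, there is a constant $C$ such that the following hold.
\begin{enumerate}
\item If $\pi_1(B(x_i,2))=1$, every loop at $x_i$ of length at most $6$ is $C$-contractible.
\item If $\pi_1(B(x_i,2))=\Z$, it is generated by a loop $g_i$ of length at most $C$, and every loop at $x_i$ of length at most $6$ is $C$-homotopic to $g_i^k$ for some $|k|\le C$.
\end{enumerate}
\end{lem}

\begin{proof}
We may assume $\rho\le1$. Take a maximal $\rho/100$-separated set in $B(x_i,8)$ containing $x_i$. Join points at distance less than $\rho/10$ by edges and fill all triangles, obtaining a complex $K'$. Let $K$ be the subcomplex spanned by the points in $B(x_i,4)$. The number of vertices is bounded, so we may assume that $(K',K)$ does not depend on $i$.

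A loop of length at most $6$ is homotopic, with bounded length, to one of finitely many edge loops in $K$. Two fixed edge loops that are homotopic in $K'$ are homotopic in $N_i$ with bounded length, since the triangles are $c$-contractible. Conversely, edge loops in $K$ that are homotopic in $B(x_i,5)$ are homotopic in $K'$, as one sees by subdividing the homotopy. Hence $\pi_1(B(x_i,2))$ is identified with the image of $\pi_1(K)$ in $\pi_1(K')$, and both claims follow.
\end{proof}

\begin{lem}\label{tame}
If $\dim X\ge2$ and $W_i$ is simply connected, then $(N_i,x_i)$ is tame.
\end{lem}

\begin{proof}
In case (1) of Theorem \ref{rescale}, apply Lemma \ref{shorten}(3) with inner radius far below the injectivity radius. This settles the case $\dim X=3$. In case (2), $\delta_i^{-1}N_i$ has a $3$-dimensional limit, so it is tame at every point of that limit. By compactness it satisfies the hypotheses of Lemma \ref{net}. Thus loops at $\hat x_i$ of length at most $6\delta_i$ are $C\delta_i$-contractible. Apply Lemma \ref{shorten}(3) with inner radius $2\delta_i$.
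\end{proof}

\begin{lem}\label{cover}
Proposition \ref{local} holds when $\Gamma_i=\pi_1(W_i)$ is $\Z$ or $\Z^2$.
\end{lem}

\begin{proof}
Case (2) of Theorem \ref{rescale} holds, so $\Gamma_i$ is generated by loops of length at most $5\delta_i$. Enlarge the metrics by factors tending to infinity sufficiently slowly. Then the $f_i$ and these generators remain small, $X$ is replaced by its tangent cone at $x$, and the radius of $W_i$ tends to infinity. We may also move the base point to $\hat x_i$.

The universal covers $(\tilde W_i,\tilde x_i,\Gamma_i)$ converge equivariantly to a triple $(Z,o,G)$ with $Z/G=X$; see \cite{fy}. We claim that either $\dim Z=3$, or $Z$ is a half-plane and $o\in\partial Z$. Granting this, the local models of $\tilde W_i$ are contractible, and $(\tilde W_i,\tilde x_i)$ is tame by Lemma \ref{tame}. The loops of $f_i$ lift to paths with common endpoints. These paths have a small null-homotopy, which we project to $N_i$.

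To prove the claim, suppose $\dim Z\le2$. Since $\Gamma_i$ is infinite and has small generators, the orbit $Go$ contains an unbounded connected set. A non-negatively curved space with an unbounded orbit of isometries contains a line, by the argument of J. Cheeger and D. Gromoll \cite{cg}, and therefore splits. As $Z/G$ is non-compact, $Z$ is a plane or a half-plane, the identity component of $G$ consists of the translations in one direction, and $\dim X=1$. If $Z$ is a half-plane, then $X$ is a ray with endpoint $x$, and $o\in\partial Z$. It remains to exclude $Z=\R^2$. In this case $Go$ is a line.

Suppose $X$ is a line, so that $\Gamma_i=\Z^2$. Choose small non-trivial elements $u_i\in\Gamma_i$. The limit of the groups $\langle u_i\rangle$ is transitive on $Go$. Hence each element that moves $\tilde x_i$ by at most $1$ is congruent modulo $u_i$ to one that moves it by at most $1/2$. By induction on word length in the small generators, this holds for every element. So $\Gamma_i/\langle u_i\rangle$ is finite, which is absurd.

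Suppose $X$ is a ray, so that $\Gamma_i=\Z$. Then some element of $G$ fixes $o$ and exchanges the two sides of $Go$. The group $\Gamma_i$ acts on the simply connected preimage of $B(\hat x_i,1)$, which is covered by the translates of $B(\tilde x_i,1)$. By A. M. Macbeath's theorem \cite{macbeath}, $\Gamma_i$ is presented by the elements that move $\tilde x_i$ by less than $2$, with the relations $gh=k$ that hold among them. Recording whether such an element exchanges the sides therefore defines a non-trivial homomorphism $\Gamma_i\to\Z_2$. On the other hand, by Theorem \ref{SY}(2), $\Gamma_i$ is generated by small loops at a point at distance $1/2$ from $\hat x_i$. These do not exchange the sides, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
It remains to prove tameness when $\dim X=1$ and $W_i$ is simply connected. Case (1) of Theorem \ref{rescale} is treated as in Lemma \ref{tame}. In case (2), put $N_i'=\delta_i^{-1}N_i$ and let $Y$ be its limit. As in Lemma \ref{tame}, it suffices to check the second hypothesis of Lemma \ref{net}. By compactness, this amounts to showing that small loops $\alpha_i$ in $N_i'$, based at points $y_i\to y\in Y$, are contractible with bounded length. If $\dim Y=3$ or $y\in\partial Y$, this follows from Lemma \ref{tame}. So let $y$ be an interior point of a surface $Y$.

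All balls in $N_i'$ about $\hat x_i$ of fixed radius at least $2$ are simply connected. Apply Theorem \ref{SY}(1) to a large subsurface of $Y$. An exceptional orbit would be non-trivial in the orbifold fundamental group of this bordered surface, so there is none in any fixed ball. If there were no fixed points, the orbits would be essential in a Seifert manifold with boundary. Hence $\partial Y\neq\emptyset$. Dragging the orbit through $y_i$ along a minimizing geodesic to a fixed point contracts it with bounded length.

Now apply Theorem \ref{rescale} to $(N_i',y_i)$. The local model has the homotopy type of a circle, so we obtain scales $\delta_i'$ with a $3$-dimensional limit. Lemma \ref{net}(2) provides a generator $g_i$ of length $O(\delta_i')$. By Lemma \ref{cover}, there is a small homotopy from $g_i^{\pm1}$ to the orbit through $y_i$. So $g_i$, and with it every loop at $\hat y_i$ of length at most $6\delta_i'$, is contractible with bounded length. By Lemma \ref{shorten}(3), so is $\alpha_i$.
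\end{proof}

\section{Proof of the Main Result}\label{sec:main}

In this section $M_i$ is a sequence of closed oriented $3$-manifolds such that
\begin{equation}\label{star}
\sec\ge-\kappa_i\to0,\qquad\FR(M_i)\to0,\qquad\diam(M_i)\to\infty,\qquad l(M_i)\to\infty.
\end{equation}
We will show that no such sequence exists. Note that \eqref{star} is preserved when all the metrics are multiplied by one constant.

\begin{lem}\label{dim}
Every pointed limit of the $M_i$ has dimension $1$ or $2$, and twisted $I$-bundles do not occur in Theorem \ref{SY}.
\end{lem}

\begin{proof}
Near a regular point of a $3$-dimensional limit, distance coordinates give maps $M_i\to S^3$ of degree $\pm1$ with bounded Lipschitz constants. These extend to neighborhoods of fixed size in $L^\infty(M_i)$, contrary to $\FR(M_i)\to0$.

A twisted $I$-bundle contains a closed surface and a loop that meet an odd number of times. The fundamental group of a ball of bounded radius is generated by loops of bounded length. One of these would be non-contractible in $M_i$, contrary to $l(M_i)\to\infty$.
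\end{proof}

\begin{definition}
Fix a small $\eta>0$. A point $o\in M_i$ is a {\em tip} if $(B(o,1000),o)$ is $\eta/10$-close to $([0,1000),0)$ in the pointed Gromov--Hausdorff sense. A {\em cap point} is a point within distance $150$ of a tip. Any other point $x$ is a {\em neck point} if $(B(x,100),x)$ is $\eta$-close to $((-100,100),0)$. The remaining points are {\em broad}.
\end{definition}

Every limit based at broad points is a surface. If $\eta$ is small enough, Theorem \ref{SY} and a compactness argument give the following picture for large $i$.

Let $x$ be a neck point and $q$ a point at distance $50$ from it. The function $d_q$ has gradient of norm close to $1$ on $B(x,30)$, and
$$A(x)=\{y\in B(x,30):|d_q(y)-50|\le20\}$$
is a product of an interval with the level surface $\Sigma_x$ through $x$. This surface has diameter less than $1/10$. It is a sphere or a torus, and we call $x$ {\em spherical} or {\em toric} accordingly. Nearby neck points have the same type. A tip $o$ is surrounded by neck points. If they are spherical, $B(o,400)$ is contractible. If they are toric, it has the homotopy type of a solid torus bounded by their torus.

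Group the toric neck points into classes, joining two of them when their distance is at most $2$. For each class, the sets $A(x)$ fit together, as in \cite[Lemma 4.1]{sy05}, into a {\em tube} $T\cong T^2\times I$. The other possibility, a torus bundle over a circle, is excluded because it has a short non-contractible loop. We identify $\pi_1(A(x))$ with $H_1(T)=\Z^2$. A neck point of the class is a {\em mouth} of $T$ if it is within distance $2$ of a broad point. At each end, $T$ either has a mouth or is closed off by the solid torus around a tip.

We first define the loops $z_x$ at broad points. By compactness, each broad point $x$ is within distance $1$ of a point $y$ with a $(2,\theta)$-strainer of length $s$. Here $\theta$ is a small fixed number, and $s>0$ does not depend on $x$ or $i$. In any limit, the ball of radius $\theta s$ about such a point is nearly Euclidean, so only principal orbits lie over it. Hence the image of
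$$\pi_1(B(y,\theta s/20))\to\pi_1(B(y,\theta s/2))$$
is infinite cyclic, and in any limit it is generated by a principal orbit. Let $z_x$ be a shortest loop at $y$ representing a generator, joined to $x$ by a minimizing geodesic.

\begin{lem}\label{necklimit}
Let $x_i$ be toric neck points, with limit $X$.
\begin{enumerate}
\item If $\dim X=1$, then $\pi_1(A(x_i))$ is generated by small loops at any point of $B(x_i,5)$.
\item If $\dim X=2$, the orbits through $B(x_i,5)$ represent a primitive class of $\pi_1(A(x_i))$. There is $\lambda\in(0,1)$ such that every loop of length at most $\lambda$ based in $B(x_i,5)$ represents a multiple of this class.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), a ball of any fixed radius contains a cross-section. In (2), the limit of $A(x_i)$ is a product of an interval with a circle or an arc. It has no interior point of cone angle at most $\pi$, since its points are strained. An arc would give the cross-section $S^2$. So the domain is a circle bundle over an annulus, and a sufficiently short loop lies over a disc.
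\end{proof}

\begin{lem}\label{root}
Let $x$ be a toric neck point and $a\in\pi_1(A(x))$. Suppose that a loop of length at most $5$ meeting $B(x,1)$ represents $ka$ with $k\ne0$. Then $a$ is represented by a loop at $x$ of length at most $70$ that lies in $B(x,13)$.
\end{lem}

\begin{proof}
For large $i$ the function $\min\{d_q,62\}$ is $\frac1{20}$-concave on $A(x)$. Its gradient flow for time $30$ is therefore $e^{3/2}$-Lipschitz; see \cite{petrunin}. This flow carries the given loop to a loop of length at most $40$ in the torus $\{d_q=62\}\cap A(x)$.

Identify this torus topologically with $\R^2/\Z^2$. The loop lifts to a plane curve whose endpoints differ by $ka$. By H. Hopf's chord theorem \cite{hopf}, such a curve contains two points that differ by $a$. The arc between them projects to a loop in the class $\pm a$. Join this loop to $x$ by a minimizing geodesic.
\end{proof}

We now assign a primitive class $a\in H_1(T)$ to each tube. If $T$ has a mouth, choose one, call it $x_0$, and let $a$ be the class of $z_y$ for a broad point $y$ within distance $2$ of $x_0$. This class is primitive by Lemma \ref{necklimit}(2). If $T$ has no mouth, both ends are closed off by solid tori, and we let $a$ be the meridian of one of them. The next lemma is where the absence of short closed geodesics restricts the geometry of the tubes.

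\begin{lem}\label{tube}
For large $i$, the following hold for each tube $T$ and each of its neck points $x$.
\begin{enumerate}
\item Some non-zero multiple of $a$ is represented by a loop of length at most $5$ that meets $B(x,1)$.
\item If $y$ is a broad point within distance $2$ of $x$, then $z_y$ represents $\pm a$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $l(M_i)>1$, every loop of length at most $1$ can be contracted by a free homotopy that does not increase length. All contractions below are of this kind.

Suppose first that $T$ has no mouth, so that (2) is vacuous. The torus $\Sigma_x$ divides $M_i$ into two solid tori, with meridians $a$ and $a'$. Choose a loop at $x$ of length at most $1$ whose class is not in $\Z a'$, and contract it. Record its class in $H_1(T)$ whenever its base point lies on $\Sigma_x$, and record $0$ at the end. The recorded class changes finitely many times. Each change is a multiple of $a$ or of $a'$, because in the meantime the loop stays in a collar neighborhood of one solid torus. Hence some change is a non-zero multiple of $a$. It is the difference of two loops of length at most $1$ based on $\Sigma_x$, which proves (1).

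Now suppose that $T$ has the mouth $x_0$. If the lemma fails, it fails along a sequence of tubes and points $x$ for which the limits at $x_0$ and at $x$ exist. The limit at $x_0$ is a surface.

{\em Claim.} Let $x'$ be neck points of $T$ at which the limit is also a surface, and let $a'$ be the class of the orbits there. Then $a'=\pm a$, and no sequence of neck points between $x_0$ and $x'$ has a $1$-dimensional limit.

Choose $\lambda$ as in Lemma \ref{necklimit}(2) for both $x_0$ and $x'$. Let $S$ be the part of $T$ between $\Sigma_{x_0}$ and $\Sigma_{x'}$. Suppose that two loops of length at most $\lambda/2$, based at one point of $S$, have independent classes $u$ and $v$. One of $u$, $v$ and $u+v$ lies in neither $\Z a$ nor $\Z a'$. Contract the corresponding loop. It stays essential in $T$ while its base point is in $S$, so the base point must reach $\Sigma_{x_0}$ or $\Sigma_{x'}$. This contradicts the choice of $\lambda$.

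Thus at each point of $S$ the loops of length at most $\lambda/2$ span at most a line in $H_1(T;\R)$. By Lemma \ref{necklimit} and compactness, each point of $S$ carries an essential loop of length at most $\lambda/4$. So there is such a line at each point, and it is locally constant, hence constant. The claim follows.

If the limit at $x$ is a surface, the claim with $x'=x$ gives both (1) and (2). Suppose the limit at $x$ is $1$-dimensional. Then (2) is vacuous. By the claim, $T$ has no mouth beyond $x$. So the side of $\Sigma_{x_0}$ that contains $x$ is a solid torus $U$.

By Lemma \ref{necklimit}(1), some small loop at $x$ is essential in $U$. Contract it. Let $t_1$ be the first time its base point reaches $\Sigma_{x_0}$, and let $t_0$ be the last earlier time at which the base point lies on $\Sigma_x$. At time $t_1$ the loop represents a multiple of $a$, by Lemma \ref{necklimit}(2). This multiple is non-zero, since it is non-zero in $\pi_1(U)$. Between $t_0$ and $t_1$ the loop stays in $T$. The loop at time $t_0$ therefore proves (1).
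\end{proof}

\begin{prop}\label{field}
For large $i$ there are loops $z_x$ at all points $x\in M_i$, of length at most $1000$, with the following property. If $d(x,y)\le1$, then $z_x$ is homotopic in $B(x,1000)$ to $[x,y]\,z_y^{\pm1}\,[y,x]$.
\end{prop}

\begin{proof}
We have already defined $z_x$ at broad points. At toric neck points, Lemmas \ref{root} and \ref{tube} give a loop $z_x$ in the class $a$. At a cap point that closes off a tube, join $x$ by a minimizing geodesic to a neck point $y$ at distance $200$ from the tip, and use $z_y$. At spherical neck points, and at the cap points they surround, let $z_x$ be trivial.

For two broad points the property holds in every limit, because a principal orbit can be dragged along any path that avoids the singular orbits. Hence it holds for large $i$. For a toric neck point $x$ and a nearby broad or neck point, both loops represent $\pm a$ in the abelian group $\pi_1(A(x))$. Near a tip $o$ that closes off a tube, both loops represent the image of $\pm a$ in $\pi_1(B(o,400))=\Z$. In the remaining cases both loops lie in a simply connected set of the form $A(x)$ or $B(o,400)$.
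\end{proof}

We can now complete the proof of the main theorem, whose statement we recall.

\begin{thmone}
There are constants $c,C>0$ such that every closed oriented Riemannian $3$-manifold $M$ with $\sec\ge -c/\FR(M)^2$ satisfies $l(M)\le C\,\FR(M)$.
\end{thmone}

\begin{proof}
Otherwise there are $M_i$ with $\FR(M_i)=1$, $\sec\ge-1/i$ and $l(M_i)\to\infty$. Their volumes are bounded below by \cite{gromov}. By \cite{nr03}, $l$ is bounded on manifolds with $\sec\ge-1$, bounded diameter and volume bounded below. So $\diam(M_i)\to\infty$. Shrinking the metrics sufficiently slowly, we obtain \eqref{star}. By Lemma \ref{dim}, Proposition \ref{local} applies along every sequence of base points.

Suppose first that all local models, along all sequences of base points, are simply connected. Then Proposition \ref{local} shows that, for large $i$, every loop of length at most $7\FR(M_i)$ is $1$-contractible. Proposition \ref{sweep} gives $l(M_i)\le12$, a contradiction.

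So some local model is not simply connected. We choose base points $p_i$ as follows. If some limit is a surface, let $p_i$ converge to a regular point of it. Otherwise there are no broad points for large $i$, and $M_i$ is a single tube closed off by two solid tori. In this case let $p_i$ lie in the middle of the tube.

For a small fixed $\tau>0$, apply Proposition \ref{field} to $\tau^{-1}M_i$. The loop $z_{p_i}$ is homotopic to a principal orbit in the first case, and represents $a$ in the second. In both cases it has infinite order in $\pi_1(B(p_i,20\sigma))$ for some $\sigma>0$ independent of $\tau$ and $i$, where the ball is taken in $M_i$. Now let $\tau=\tau_i$ tend to zero slowly, and put $\varepsilon_i=1000\tau_i$. We obtain loops $z_x$ of length at most $\varepsilon_i$ such that, for sufficiently close points, $z_x$ and $z_y^{\pm1}$ are homotopic in $B(x,\varepsilon_i)$.

Triangulate $M_i$ finely, with $p_i$ as a vertex. Call a vertex $v$ {\em essential} if $z_v$ is not $\sigma$-contractible. In particular $p_i$ is essential. Let $N_0$ be the union of the tetrahedra that have an essential vertex. No vertex of $\partial N_0$ is essential.

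Along any sequence of essential vertices $v$, Proposition \ref{local} shows that $z_v$ is non-trivial in the local model. That model therefore has the homotopy type of $S^1$ or $T^2$. It is aspherical, and $z_v$ has infinite order in it. Consequently, for large $i$, $z_v$ has infinite order in $\pi_1(B(v,2\varepsilon_i))$ for every essential vertex $v$. So on each edge $xy$ of $N_0$ the sign relating $z_x$ to $z_y$ is unique, and these signs form a cocycle. Let $\pi:N\to N_0$ be the corresponding double cover. Assign the loops $z_x$ and $z_x^{-1}$ to the two vertices over $x$.

We extend this assignment to a section over $\pi$, one skeleton at a time, so that the maximal length tends to zero. Suppose the extension to the $(j+1)$-skeleton fails, where $j\le2$. Then there is a sequence of simplices whose boundary data form a small sequence of maps from $S^j$ to a based loop space, with no small null-homotopies along any subsequence. But these maps are null-homotopic in the loop space of the local model. For $j=0$ this holds by the choice of signs. For $j=1,2$ it holds because the simplex lies next to an essential vertex, so the model is aspherical. This contradicts Proposition \ref{local}.

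For large $i$ the resulting section satisfies the hypotheses of Proposition \ref{section}. Hence $l(M_i)\le9\sigma$, contradicting \eqref{star}.
\end{proof}

\section{Applications of Theorem \ref{main}}\label{sec:app}

We begin with the volume estimate stated in the introduction.

\begin{thmtwo}
There are constants $v_0,C>0$ with the following property. If $M$ is a closed Riemannian $3$-manifold with $\sec\ge-1$ in which every unit ball has volume at most $v\le v_0$, then $l(M)\le Cv^{1/3}$. In particular, $l(M)\le C\vol(M)^{1/3}$ whenever $\vol(M)\le v_0$.
\end{thmtwo}

\begin{proof}
Let $M'$ be $M$ if $M$ is orientable, and its orientation cover otherwise. Unit balls in $M'$ have volume at most $2v$, and $l(M)\le l(M')$. L. Guth \cite{guth} proved that there is $\delta>0$ such that a closed $3$-manifold with filling radius at least $R$ contains an $R$-ball of volume at least $\delta R^3$. Put $R=(4v/\delta)^{1/3}$, and choose $v_0$ so that $R\le\min\{1,\sqrt c\}$, with $c$ as in Theorem \ref{main}. Then $\FR(M')<R$, and Theorem \ref{main} applies to $M'$.
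\end{proof}

Cheeger's lemma \cite{cheeger} shows that, under a lower curvature bound and an upper diameter bound, a short closed geodesic forces the volume to be small. In dimension three the converse now holds as well.

\begin{cor}
For each $D>0$ there is $C(D)$ such that every closed Riemannian $3$-manifold with $\sec\ge-1$ and diameter at most $D$ satisfies
$$l(M)\le C(D)\vol(M)^{1/3}.$$
For a sequence of such manifolds, $\vol(M_i)\to0$ if and only if $l(M_i)\to0$.
\end{cor}

\begin{proof}
If $\vol(M)\le v_0$, apply Theorem \ref{volume}. If $\vol(M)>v_0$, then $l(M)$ is bounded in terms of $D$ and $v_0$ by \cite{nr03}. The last assertion follows from the inequality and Cheeger's lemma.
\end{proof}

\end{document}
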